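# Incremental Single-Source Shortest Paths in Directed Graphs in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In incremental Single-Source Shortest Paths (SSSP), a directed graph with weights in $[1,W]$ receives edge insertions and weight decreases, and we must track the distances from a fixed source. Probst Gutenberg, Vassilevska Williams and Wein [STOC'20] maintained $(1+\varepsilon)$-approximate distances in total time $\tilde O(n^2\log W/\varepsilon^{2.5})$, which is near-linear only for very dense graphs. The best bound for general graphs is $m^{1+o(1)}\log W/\varepsilon$.

We give the first near-linear algorithm for all densities. Its total update time is $\tilde O(m\log W/\varepsilon)$. It is Las Vegas, works against an adaptive adversary, and reports paths. The same method solves incremental cycle detection in $\tilde O(m)$ total time.

## 1 Introduction

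A dynamic graph is *incremental* if every update inserts an edge or lowers a weight. We study incremental SSSP in directed graphs. Given a source $s$, a data structure must maintain estimates with $d(s,v)\le \hat d(v)\le(1+\varepsilon)d(s,v)$ for all vertices $v$. We write $n$ for the number of vertices and $m$ for the final number of edges, and we measure the time spent on all updates together.

### 1.1 Motivation

Dijkstra's algorithm solves the static problem in near-linear time. The incremental approximate problem also takes near-linear time if the updates are known in advance [GK25, MMN+25]. Whether the same holds online has remained open (see [GK25]). The fastest algorithms for general graphs rely on dynamic min-ratio cycle data structures, whose overhead exceeds every power of $\log m$.

### 1.2 Prior Work

**Combinatorial algorithms.** We suppress $\varepsilon$ and $W$ here. The ES-tree [ES81] takes $\tilde O(mn)$ time, and [HKN14] improved on it against an oblivious adversary. The deterministic $\tilde O(n^2)$ algorithm of [PVW20] settled very dense graphs. For sparse graphs, [CZ21] and then [KMP22] led to $\tilde O(m^{3/2})$ deterministic and $\tilde O(m^{4/3})$ randomized time.

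**Interior point methods.** Building on [CKL+22], Chen et al. [CKL+24] obtained $m^{1+o(1)}$ time for a single pair of vertices and for cycle detection. Liu [Liu25] extended this to SSSP. Cui, Li, Miao and Wang [CLMW26] improved the dependence on $\varepsilon$ and reached $m^{1+o(1)}\log W/\varepsilon$, the best bound to date. These algorithms are deterministic. Even the faster min-ratio cycle solver of [KMPS26] has overhead $\exp(O(\log^{20/21}m\log\log m))$.

### 1.3 Results

Throughout, $\tilde O$ hides a fixed power of $\log(m/\varepsilon)$.

**Theorem 1.1.** *Let $G$ be a directed graph with weights in $[1,W]$ that undergoes $\Delta$ edge insertions and weight decreases. For a source $s$ and $\varepsilon\in(0,1]$, a randomized data structure explicitly maintains estimates that always satisfy $d(s,v)\le\hat d(v)\le(1+\varepsilon)d(s,v)$. With high probability its total time is*
$$\tilde O(m\log(2W)/\varepsilon)+O(n+\Delta),$$
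*even if the adversary sees all past random choices. It reports a path to $v$ of weight at most $\hat d(v)$ in time linear in the number of its edges.*

Taking $\varepsilon<1/n$ gives exact distances in unweighted graphs. So under the OMv hypothesis [HKNS15], no algorithm that is near-linear in $m$ has a smaller exponent of $1/\varepsilon$.

**Theorem 1.2.** *With high probability, the first insertion that creates a directed cycle in an incremental graph can be detected in total time $\tilde O(m)$.*

Unlike the algorithms of [PVW20, Liu25, CLMW26], ours is randomized. A deterministic near-linear bound remains open. The hidden power of the logarithm is very large, and we have not tried to reduce it.

## 2 Preliminaries

We assume that $\varepsilon$ is a power of two, that weights fit in a machine word, and that $\log W\le m^{O(1)}$. We may assume that $m$ is known, by restarting whenever it doubles.

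Let $\Lambda$ be a power of two of size about $C\log^2(2m/\varepsilon)$, and let $P=\Lambda^c$. Here $c$ and then $C$ are sufficiently large integer constants. Entropies use natural logarithms.

Besides the Chernoff–Hoeffding bounds, we use two standard facts.

**Fact 2.1** (symmetrization [Pol84]). *Let $X=\sum_y X_y$ be a sum of independent random functions with $\operatorname{Var}X(a)\le t^2/8$ for all $a$. For independent uniform signs $\epsilon_y$,*
$$\Pr\big[\sup_a|X(a)-\mathbb EX(a)|>t\big]\le 4\Pr\big[\sup_a|\textstyle\sum_y\epsilon_yX_y(a)|>t/4\big].$$

**Fact 2.2** (Nemirovski's inequality [DGVW10]). *If $\bar V$ is the mean of $k$ independent copies of $V\in\mathbb R^T$, then $\mathbb E\|\bar V-\mathbb EV\|_\infty^2\le O(\log(2T)/k)\,\mathbb E\|V\|_\infty^2$.*

## 3 Algorithm Overview

Lower bounds on distances are certified by a potential $\psi$ with $\psi(v)-\psi(u)\le w(u,v)$ on every edge. As in [CKL+24], a logarithmic barrier turns these inequalities into two-sided constraints. A *solver* then either certifies that the constraints are consistent or pushes flow around a violated cycle. As in [Liu25], vertices whose estimates cannot be certified are handed to a smaller instance. Section 6 carries this out.

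Known solvers use a hierarchy of shrinking graphs in which each update causes several updates on the next level. The product of these factors is the $m^{o(1)}$ overhead. We avoid it with two ideas.

**Virtual edges are paid for in advance** (Section 5). The solver may impose a *levy* on a path, which permanently takes away a little of the flow on it. A virtual edge backed by levies stays valid whatever later happens to that path, so changes on one level need not be passed upward. A virtual edge is discarded only after heavy use, or after it has been stretched so far that the progress made pays for replacing it.

**Few virtual edges suffice** (Section 4). We group $N$ points into stars, and accept a connection only between points that share no star. However the connections are chosen, only $\tilde O(N)$ are accepted, and their levies pay for all the stars.

## 4 The Hub Structure

A *hub structure* maintains *points*, *hubs* and *spokes*. A spoke $(h,v,o)$ joins a hub $h$ to a point $v$ and has an integer *offset* $o$. Two points are *matched* if they have spokes to a common hub. There are two operations.

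- $\textsf{Reset}(v)$ creates or restarts the point $v$. It replaces the spokes of $v$ by spokes to new hubs and changes no other spoke.
- $\textsf{Connect}(u,v,o)$ is allowed only if $u$ and $v$ are unmatched. It may change spokes anywhere.

For a real function $\phi$, the *error* of a spoke or call $(u,v,o)$ is $|\phi(v)-\phi(u)-o|$.

**Theorem 4.1.** *Suppose an adaptive adversary makes at most $N\le2^{\Lambda/2}$ resets and uses integer offsets of magnitude at most $2^\Lambda$. There is a hub structure for which the following hold with probability at least $1-2^{-2\Lambda}$.*

1. *There are at most $PN$ calls to $\textsf{Connect}$, and at most $PN$ spokes are ever created. A point has at most $P$ spokes at a time. The total time is $\tilde O(N)$.*
2. *At any time, every function $\phi$ on the points extends to the hubs so that the total error of all spokes created so far is at most $P$ times the total error of all calls to $\textsf{Connect}$.*

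We average distributions along connections and measure progress by entropy, as in the cut-matching game [KRV06, KKOV07]. The distributions are stored as coordinated samples [Bro97]. These are redrawn on a Bentley–Saxe schedule [BS80], which is known to help against adaptivity [BHM+21].

### 4.1 The data structure

Set
$$\zeta=\Lambda^{-2},\quad b=\Lambda^{10},\quad \gamma=\frac1{4b\Lambda^{40}},\quad k=\frac4\gamma,\quad Z=\frac{4k^2}{\gamma^2},\quad D=36Z^3\Lambda^2,\quad A=\frac{D+2}\zeta .$$

**Cards and shares.** A *card* $g$ has a *sample* $T(g)$. This is a set of about $b$ abstract *marks*, each with an offset. Let $q_g$ be the uniform distribution on these (mark, offset) pairs.

A *share* is a pair (card, offset), and every point holds $Z$ shares. A *mixture* $\alpha$ is a measure on shares of mass at most 1. It defines a measure $\alpha q$ on (mark, offset) pairs: choose a share $(g,o)$ from $\alpha$, choose a pair from $q_g$, and add $o$ to its offset.

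Let $\alpha_v$ be uniform on the shares of $v$, and let $\beta_v$ be the marginal of $\alpha_vq$ on marks. Call $v$ *diffuse* if $\sum_x\min(\beta_v(x),2\gamma)>1/2$.

**Reset.** Discard the shares of $v$. Create a *source card* $g$ with $b$ new marks of offset 0, and give $v$ the $Z$ shares $(g,0)$.

**Connect.** Pair up the shares of $u$ and $v$. Let $d_j$ be $1/Z$ times the difference of the mark distributions in pair $j$, so that $\beta_u-\beta_v=\sum_jd_j$. Choose signs one at a time so that $\pm d_j$ has nonpositive inner product with the signed sum so far. Swap the pairs whose sign is negative. A share moving to $v$ gains offset $o$, and a share moving to $u$ gains $-o$. Afterwards
$$\|\beta_u-\beta_v\|_2^2\le 2/Z.\tag{1}$$

**Commit.** While some point $v$ is diffuse, create a new card $g$ whose *parents* are the shares of $v$, and replace those shares by $Z$ shares $(g,0)$. These cards are numbered $1,2,\dots$. If $g$ has number $t$ and $2^j$ is the largest power of two dividing $t$, resample the interval $I=(t-2^j,t]$. Thus the numbered cards always form at most $\Lambda$ *blocks*, each last resampled as a whole.

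**Resampling $I$.** From $g\in I$, move to uniformly random parents, adding their offsets, until a card outside $I$ is reached. Call the resulting mixture $\pi_g$.

For this computation, split every mark of the outside parent cards into two new marks of half the mass. This turns $q_u$ into a distribution $p_u$. The outside cards keep their own samples. For $g\in I$ put $p_g=\pi_gp$. We do not compute $p_g$.

Each new mark $y$ draws an independent uniform $h_y\in(0,1]$, whose bits are generated as needed. Compute the nonzero values of the counters
$$n_u(y)=\lfloor Ab\,p_u(y)/h_y\rfloor\quad(u\notin I),\qquad n_g(y)=\Big\lfloor\frac1Z\sum_{\text{parents }(u,o)\text{ of }g}n_u(y)\Big\rfloor\quad(g\in I).$$
A nonzero counter $n_g(y)$ picks a parent $(u,o)$ with probability proportional to $n_u(y)$. Its offset is $o$ plus the offset of $y$ at $u$. Finally, set $T(g)=\{y:n_g(y)\ge A\}$, with these offsets.

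**Ages.** A point is *touched* when it is reset, connected or committed, or when the card of one of its shares is resampled. Every touch adds 1 to the *age* of each of its shares. Before this increment, the shares of a source card have age 0, and the shares made by a commit have the average age of the parents, rounded up. If an age exceeds $D$, we reset the point at once.

**Keys.** At the end of an operation, each touched point $v$ loses its spokes, and we record a *snapshot* of its state. The snapshot has $k$ *keys* $(a,\kappa)$, one for each $a\in\{0,\dots,k-1\}$, where
$$\kappa(x)=\max\big(0,\lfloor\beta_v(x)/\gamma-a/k\rfloor\big).$$
We append the snapshot to a list kept for each of these keys.

Fix a key and let $\Omega=\{(x,t):0\le t<\gamma\kappa(x)\}$. Since $v$ is not diffuse, $\Omega$ has measure at least $1/2$. A snapshot $i$ in the list defines a function $o_i$ on $\Omega$: lay out the pairs of $\alpha_vq$ with mark $x$ along $[0,\beta_v(x))$, and read the offset at $t$. Let $\operatorname{dev}(i,j)$ be the least $\lambda$ such that $o_i-o_j$ is within $\lambda$ of some constant outside a set of measure at most $1/100$.

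**Hubs.** Whenever the length of a list becomes a power of two, draw $4\Lambda$ random members. Keep the one, $\rho$, that minimizes $\sum_j\operatorname{dev}(\rho,j)$, and replace the key's hub by a new hub with *reference* $\rho$. Every point whose latest snapshot $i$ has this key gets a spoke to the key's current hub. Its offset is the lower median of $o_i-o_\rho$ on $\Omega$.

We analyze the run until some count of events reaches $2^\Lambda$. The bounds we obtain show that this never happens.

### 4.2 Properties of the samples

For measures $\mu,\nu$ on (mark, offset) pairs, define
$$M(\mu,\nu)=\sum_y\min_t\big[\mu(y,\text{offset}>t)+\nu(y,\text{offset}\le t)\big].$$
This function is monotone, concave and homogeneous, and hence superadditive. If mass of $\mu$ is paired with mass of $\nu$ that has the same mark and no larger offset, then the paired mass is at most $M(\mu,\nu)$.

**Lemma 4.2.** *Conditioned on the past, a resampling of $I$ satisfies the following with probability at least $1-2^{-4\Lambda}$.*

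- **(a)** *Each $g\in I$ has $\big||T(g)|-b\big|\le2\zeta b$ and at most $2Ab$ nonzero counters.*
- **(b)** *For all $U\subseteq I$, $\ \sum_y\max_{g\in U}q_g(y)\le\sum_y\max_{g\in U}p_g(y)+4\zeta|U|$.*
- **(c)** *For all mixtures $\alpha,\alpha'$ on cards of $I$ with integer offsets of magnitude at most $2^{3\Lambda}$, $\ M(\alpha q,\alpha'q)\le M(\alpha p,\alpha'p)+5\zeta$.*

*Proof.* By (a) for earlier cards, $bp_g(y)\le1$. The age limit implies that the walk defining $\pi_g$ visits at most $D+2$ cards in expectation. Each card loses less than 1 to rounding, so
$$Ab\,p_g(y)/h_y-\zeta A\le n_g(y)\le Ab\,p_g(y)/h_y .\tag{2}$$
Thus $y\in T(g)$ if $h_y\le bp_g(y)/(1+\zeta)$, and only if $h_y\le bp_g(y)$. Different marks are independent, so (a) follows from the Chernoff bound.

The size of $\bigcup_{g\in U}T(g)$ is a sum of independent indicators with mean at most $b\sum_y\max_{g\in U}p_g(y)\le b|U|$. It exceeds the first of these bounds by $\zeta b|U|$ with probability at most $e^{-\zeta^2b|U|/3}$. There are at most $2^{\Lambda j}$ sets of size $j$. A union bound, followed by division by $(1-2\zeta)b$, gives (b).

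For (c), let $\tilde q_g$ give mass $1/b$ to each pair in the sample of $g$. Fix $h_y$ with $y\in T(g)$. The offset of $y$ is inherited along a given parent path of length $j$, ending at $u\notin I$, with probability at most $Z^{-j}n_u(y)/n_g(y)$. By (2), this is at most $(1+\zeta)Z^{-j}p_u(y)/p_g(y)$. Hence $\mathbb E\tilde q_g\le(1+\zeta)p_g$ on pairs, and concavity gives
$$\mathbb E\,M(\alpha\tilde q,\alpha'\tilde q)\le M(\alpha p,\alpha'p)+\zeta.$$
It remains to bound the deviation from this expectation by $\zeta$, uniformly in $\alpha,\alpha'$. Then (c) follows from $q_g\le\tilde q_g/(1-2\zeta)$.

Pad $(\alpha,\alpha')/2$ to a probability vector $a$ with a dummy coordinate. Then
$$M(\alpha\tilde q,\alpha'\tilde q)=\sum_yX_y(a),\qquad X_y(a)=2\min_t\langle a,v_{y,t}\rangle .$$
The entries of $v_{y,t}$ are $0$ or $1/b$, and a coordinate belonging to $g$ is zero unless $y\in T(g)$. There are $2^{O(\Lambda)}$ coordinates and relevant thresholds $t$. Since $0\le X_y\le1/b$, the sum has variance $O(1/b)$. By Fact 2.1, it suffices to bound $\sup_a|\sum_y\epsilon_yX_y(a)|$ for fixed samples satisfying (a).

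We use Maurey's sampling argument and chaining. Let $a_j$ be the empirical distribution of $2^j$ draws from $a$. Fact 2.2 and $|T(g)|\le2b$ show that some outcome has
$$\sum_y\big(X_y(a)-X_y(a_j)\big)^2=O\big(\Lambda/(2^jb)\big).$$
Fix such an $a_j$ for each $a$. There are $2^{O(2^j\Lambda)}$ possible pairs $(a_j,a_{j+1})$. By Hoeffding's inequality, with probability $1-2^{-6\Lambda}$, all signed sums for $a_0$ and all increments from $a_j$ to $a_{j+1}$ are $O(\Lambda/\sqrt b)$. By Cauchy–Schwarz, so is the remainder after $j=2\Lambda$. The supremum is therefore $O(\Lambda^2/\sqrt b)\le\zeta/4$. ∎

From now on we assume that all resamplings satisfy the lemma. We also assume that for each reference $\rho$, the sum $\sum_j\operatorname{dev}(\rho,j)$ is at most twice its average over the list. By Markov's inequality, this fails with probability at most $2^{-4\Lambda}$ per hub. None of these events depends on $\phi$.

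### 4.3 Running time analysis

Offsets play no role in this subsection. For a distribution $\pi$ on cards, let
$$\mathcal I(\pi;p)=H\Big(\sum_g\pi(g)p_g\Big)-\sum_g\pi(g)H(p_g)$$
be the mutual information between the card and its mark. The next lemma shows that sampling adds little information. It is in the spirit of [LE18], but holds for all $\pi$ at once.

**Lemma 4.3.** *After resampling $I$, every distribution $\pi$ on $I$ has $\mathcal I(\pi;q)\le\mathcal I(\pi;p)+3\ln\Lambda$.*

*Proof.* Let $f_y$ be the nonincreasing function on $(0,1]$ that is distributed like $p_g(y)$ for $g\sim\pi$, and put $Q_y=\int f_y$. Draw $(y,r)$ with density $f_y(r)$. Then $\mathcal I(\pi;p)=\mathbb E\ln(f_y(r)/Q_y)$. Define $J_p=\mathbb E\ln(1/r)$. We have
$$J_p-2\ln(1+J_p)\le\mathcal I(\pi;p)\le J_p .\tag{3}$$
The upper bound follows from $rf_y(r)\le Q_y$. For the lower bound, use that the relative entropy to the probability density $Q_y/\big(r(1+\ln(1/r))^2\big)$ is nonnegative, and then apply Jensen's inequality.

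For independent $g_1,\dots,g_j\sim\pi$, put
$$F_p(j)=\frac1j\,\mathbb E\sum_y\max_{i\le j}p_{g_i}(y)=\mathbb E(1-r)^{j-1}.$$
Then $J_p=\sum_{j\ge1}F_p(j+1)/j$ and $F_p(j)\le\min(1,|I|/j)$. So $J_p\le\Lambda+2$, and the terms with $j>|I|$ contribute at most 1.

The same statements hold for $q$. By (b), $F_q\le F_p+4\zeta$, and so $J_q\le J_p+2$. Apply (3) to both $p$ and $q$. ∎

Let $N'$ be the number of resets, including those caused by age.

**Lemma 4.4.** *There are at most $2\Lambda N'$ commits.*

*Proof.* Consider a dyadic interval $I$ of cards. Give each source card and each earlier card the distribution it had just before $I$ began (source cards never change). Extend to $I$ by exact averaging over parents, and call the result $p^I$. Define
$$\mathcal G(I)=\sum_{g\in I}\Big(H(p^I_g)-\operatorname*{avg}_{\text{parents }u}H(p^I_u)\Big).$$
Let $e_I(u)$ be the fraction of the $Z$ shares of $u$ that are parents of cards in $I$. For $g\in I$, put $\omega_g=1-e_I(g)$. Every function $F$ on cards satisfies
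$$\sum_{g\in I}\Big(F(g)-\operatorname*{avg}_{\text{parents }u}F(u)\Big)=\sum_{g\in I}\omega_gF(g)-\sum_{u\notin I}e_I(u)F(u).$$
Taking $F$ to be the probability of exiting at $u$ gives $\sum_g\omega_g\pi_g(u)=e_I(u)$. Taking $F$ to be entropy then gives
$$\mathcal G(I)=\sum_{g\in I}\omega_g\,\mathcal I(\pi_g;p^I).\tag{4}$$
This identity holds for any choice of distributions outside $I$.

*Single cards.* A diffuse $\beta_v$ has mass at least $1/4$ on entries that are at most $8\gamma$, and all its entries are at most $2/b$. Each parent has entropy at most $\ln(2b)$. Hence
$$\mathcal G(\{g\})\ge\tfrac14\ln\frac1{4\gamma b}-\ln4\ge9\ln\Lambda .$$

*Merging halves.* Let $I$ have halves $I_1,I_2$. The cards of $I_1$ contribute exactly $\mathcal G(I_1)$ to $\mathcal G(I)$. The cards of $I_2$ contribute the right side of (4) for $I_2$, with $p^I$ in place of $p^{I_2}$. Outside $I_2$, these two families differ only in that $p^{I_2}$ uses the resampled distributions on $I_1$.

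Let $\pi$ be an exit distribution of $I_2$ with mass $t$ on $I_1$. Condition on whether the card lies in $I_1$. The chain rule and Lemma 4.3 give
$$\mathcal I(\pi;p^{I_2})-\mathcal I(\pi;p^I)\le t\ln(e/t)+3t\ln\Lambda\le5t\ln\Lambda+\zeta .$$
Therefore
$$\mathcal G(I)\ge\mathcal G(I_1)+\mathcal G(I_2)-5\ln\Lambda\sum_{u\in I_1}e_{I_2}(u)-\zeta|I_2| .$$

*Summing.* Suppose there are at least $T$ commits, where $T$ is a power of two. Each parent share is counted in at most one merge. Thus
$$\mathcal G((0,T])\ge9T\ln\Lambda-5T\ln\Lambda-\zeta\Lambda T\ge T.$$
All exits from $(0,T]$ are source cards, so (4) gives $\mathcal G((0,T])\le N'\ln N'\le\Lambda N'$. ∎

*Proof of Theorem 4.1(1).* Each card is resampled at most $\Lambda$ times and has at most $Z$ holders. So there are at most $3Z\Lambda^2N'$ touches other than those of $\textsf{Connect}$. Each raises $\Phi=\sum_v\|\beta_v\|_2^2$ by at most 1.

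Suppose $\|\beta_u-\beta_v\|_\infty<\gamma/k$. Then each mark separates the keys of $u$ and $v$ for at most one $a$. Only the at most $2/\gamma<k$ marks with an entry of at least $\gamma$ can do so. Hence $u$ and $v$ share a key and are matched. By (1) and the parallelogram law, a legal $\textsf{Connect}$ therefore lowers $\Phi$ by at least $(\gamma^2/k^2-2/Z)/2=1/Z$.

It follows that there are at most $9Z^2\Lambda^2N'$ touches in all. Each raises the sum of all ages by at most $2Z$, while a reset caused by age removes more than $D$. So there are at most $N'/2$ such resets, and $N'\le2N$.

The hubs of a list of length $\ell$ receive at most $4\ell$ spokes. A point has $k$ spokes at a time. The work is $\tilde O(1)$ per touch, per resampled card and per list entry. ∎

### 4.4 Analysis of correctness

*Proof of Theorem 4.1(2).* Fix $\phi$, and let $\mathcal E$ be the total error of the calls to $\textsf{Connect}$. For a snapshot $i$, write $\phi(i)$ for the value at its point.

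*Errors of snapshots.* A *position* is a share just after a touch of its holder. From a position, walk back to the previous position of that share. If the share was just made by a commit, move to the last position of a uniformly random parent. Stop when the creation of a source card is reached.

For a snapshot $i$, start at a uniformly random share. Let $E_i$ be 1000 times the expected total error of the calls that moved the share along this walk.

From any position reachable in this way, the expected length of the walk is at most the age, which is at most $D$. Applying Markov's inequality repeatedly, the length exceeds $2D\Lambda$ with probability at most $2^{-\Lambda}$. The transition matrix has column sums at most 1. So a fixed position receives at most $3D\Lambda$ expected visits, summed over all starting positions. A call involves $2Z$ positions, and hence
$$\sum_iE_i\le6000\,D\Lambda\,\mathcal E .\tag{5}$$

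*Snapshots with a common key.* We claim that two snapshots $i,j$ in one list satisfy
$$|o_i-o_j-(\phi(i)-\phi(j))|\le E_i+E_j\quad\text{outside a set of measure at most }1/100 .\tag{6}$$
We evaluate both snapshots with the samples that were current at the later one. This does not change their pairs on the key's marks, because resampling always replaces marks by new ones.

Let $c$ be the least value of $o_i-o_j$ that exceeds $\phi(i)-\phi(j)+E_i+E_j$, if there is one. Let $\alpha$ be the mixture of $i$. Let $\alpha'$ be the mixture of $j$ with all offsets raised by $c$. The set where $o_i-o_j\ge c$ has measure at most $M(\alpha q,\alpha'q)$.

In both mixtures, replace each card $g$ of the newest block by $\pi_g$. That block's marks occur in no other sample. By (c) and superadditivity, the replacement lowers $M$ by at most $5\zeta$. Repeat for all blocks, until only source cards remain.

Now the offsets are distributed as the sums along the backward walks. For a mark $y$ created at a point $v_y$, choose the threshold $t=\phi(i)-\phi(v_y)+E_i$ in the definition of $M$. Markov's inequality bounds the total contribution of each mixture by $1/1000$. Thus $M(\alpha q,\alpha'q)\le2/1000+5\zeta\Lambda<1/200$. Exchanging $i$ and $j$ proves (6). In particular, $\operatorname{dev}(i,j)\le E_i+E_j$.

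*Values of hubs.* Consider a hub with reference $\rho$, created when its list had $\ell$ members with mean value $\bar E$ of the $E_i$. By the choice of $\rho$, some member $j$ has $E_j+\operatorname{dev}(\rho,j)\le5\bar E$. Let $c'$ be the constant approximating $o_\rho-o_j$ in the definition of $\operatorname{dev}$. Give the hub the value $\phi(j)+c'$.

Write $o_i-o_\rho=(o_i-o_j)-(o_\rho-o_j)$. The two exceptional sets cover less than half of $\Omega$. So by (6), the spoke for snapshot $i$ has error at most $E_i+5\bar E$.

The hub gets fewer than $2\ell$ spokes. Their total error is at most $11\sum E_i$, summed over the whole list. A key has at most $\Lambda$ hubs and a snapshot has $k$ keys, so (5) finishes the proof. ∎

## 5 A Solver with Polylogarithmic Update Time

A *client* maintains a multigraph $G_0$. Each edge $a=(u,v)$ has a *target* $w_a$ and a fixed *tolerance* $\tau_a$, which is a power of two. A potential $\psi$ *satisfies* the graph if $|\psi(v)-\psi(u)-w_a|\le\tau_a$ for every edge.

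The client inserts at most $S$ edges in total, where $S$ is a power of two. It may delete edges and change targets freely. We assume that $S$ and all tolerances and their inverses are at most $(m/\varepsilon)^{O(1)}$, and that targets are dyadic numbers with $O(\log(m/\varepsilon))$ bits.

When called, the solver does one of four things:

- it *rests*;
- it announces a *push*, a vector $x$ on the edges with $\|x\|_1\le1$;
- it announces a *levy*, a vector $y\ge0$ on the edges, whose *weight* is $\|y\|_1$;
- it *overflows* and stops for good.

For a function $\phi$ on the vertices, let $z_a=(\phi(v)-\phi(u)-w_a)/\tau_a$. A push *gains* $\sum_ax_az_a$ and a levy *gains* $\sum_ay_a|z_a|$, both evaluated with the targets at the time of announcement. Let $\Gamma(\phi)$ be the total gain so far.

**Theorem 5.1.** *Let $Y=P^{25}S$. There is a solver that rests only when some potential satisfies $G_0$. Against an adaptive client, the following hold with probability at least $1-2^{-\Lambda}$.*

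1. *There are at most $128Y$ pushes. The levies have total weight at most $Y/P^2$, and each has weight at most $P^{20}$. The total time is $\tilde O(S)$, plus $\tilde O(1)$ per target change.*
2. *At all times and for every $\phi$, $\Gamma(\phi)\ge-Y/10$. After an overflow, $\Gamma(\phi)\ge9Y/10$ for every $\phi$.*

### 5.1 The data structure

Level $i$ receives a graph $G_i$ and acts as the client for $G_{i+1}$. Set
$$K=P^{30},\qquad S_i=S/P^{24i},\qquad R_i=P^{12(i+1)},\qquad n_i=P^2S_i/K .$$
Then $Y=PS_iR_i^2$ and $S_{i+1}=P^4n_i$. The last level is the first with $2S_i\le KP$. We describe level $i$ and write $R=R_i$.

**Ports and scales.** Let $[\tau_{\min},\tau_{\max}]$ be the permitted range of tolerances in $G_i$. Each end of an inserted edge gets its own permanent copy of the vertex, called a *port*. Consecutive ports of a vertex are joined by a *chain edge* with target 0 and tolerance $\tau_{\min}/(4S_i)$. The port graph has maximum degree 3.

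The *scales* are the powers of two from $\tau_{\min}/(128S_i)$ to $4S_i\tau_{\max}$.

Walks may use edges in either direction. The *length* $\tau(X)$ of a walk $X$ is the sum of its tolerances, and distances refer to these lengths. Let $w(X)$ be the signed sum of its targets, and let $\bar\tau(X)$ be $\tau(X)$ rounded up to a power of two.

**Attachments and terminals.** For each scale $r$, we run a hub structure $\mathcal A_r$ on the ports. A hub is *big* once it has received $K$ spokes. Its spokes, in order of creation, are divided into groups of $K$, and each group gets a new vertex, called a *terminal*.

Each current spoke of a big hub gives an *attachment*. This is an edge from the group's terminal to the port, with tolerance $r$ and the spoke's offset as its initial target. It disappears with the spoke. A port is *$r$-attached* if it has an attachment of tolerance at most $r$.

**Links.** For each scale $r$, we run a second hub structure $\mathcal B_r$. In it, each terminal is represented by $K$ points, called its *proxies*.

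For a terminal $c$ and a hub $h$, we count the spokes created between $h$ and the proxies of $c$. When the count reaches $K/(4P)$, we create a *link* from $h$ to $c$. It has tolerance $r$, and its initial target is a median of those spokes' offsets. The link outlives the spokes. **The links are the edges of $G_{i+1}$.**

**Steps.** A closed walk $X$ is *violated* if $|w(X)|>\tau(X)/64$. To *push* it, orient it so that $w(X)<0$. Set $x_a$ to $\tau_a/\bar\tau(X)$ times the net number of traversals of $a$.

To *levy $\mu$* on a walk $X$, set $y_a$ to $\mu\tau_a/\bar\tau(X)$ times the number of traversals of $a$.

In both cases, the coordinates in $G_i$ are announced to the client of level $i$.

**Movement and removal.** Let $\eta=1/(2P)$ for attachments and $\eta=P/(2K)$ for links. When a push at level $i$ or $i+1$ has coordinate $x_a$ on such an edge, its target increases by $\eta\tau_ax_a$. The edge *breaks* when its target is at least $R\tau_a$ away from its initial value.

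An attachment *wears out* after $2P^4$ uses in step 3 below. A link *wears out* when the levies of level $i+1$ have put total weight at least $P^{27}R$ on it.

When an attachment breaks or wears out, we reset its port in $\mathcal A_r$. When a link does, we delete it, reset the proxies of its terminal in $\mathcal B_r$, and restart its count.

The solver overflows as soon as some level $i$ reaches $128Y$ pushes, $S_i$ broken attachments, or $n_i$ broken links.

**Balls and anchors.** Suppose a port $v$ is not $r$-attached. Let $B_r(v)$ consist of the ports reachable from $v$ by paths of length at most $r$ that contain no $r$-attached port.

For any port $v$, let $r(v)$ be the least scale $r$ such that an $r$-attached port lies within distance $r$ of $v$. The *anchor* $A(v)$ is the walk that starts at a terminal $c(v)$, takes an attachment of tolerance at most $r(v)$ to a nearest such port, and follows a shortest path to $v$. Ties are broken by a fixed rule. Thus $\tau(A(v))\le2r(v)$.

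Put $N(v)=B_{r(v)/2}(v)$. By minimality of $r(v)$, this is the full ball of radius $r(v)/2$. The smallest scale never has connections or attachments, so $r(v)/2$ is a scale. If the component of $v$ has no attached port, let $N(v)$ be that component, which is its ball at the largest scale.

**Inspection.** Ports are *clean* or *dirty*, and new ports are dirty. The solver repeatedly inspects a dirty port $v$ at any level, and rests when there is none. An inspection ends at its first push or levy. If it makes neither, $v$ becomes clean.

1. Compute $N(v)$ and the anchors of $v$ and of all ports adjacent to $N(v)$. For each such port $u$, do so by *opening* $B_r(u)$ for increasing $r$. To open a ball, run its search to radius $2r$, stopping if $KP$ other ports are found. In that case one of them is unmatched with $u$ in $\mathcal A_r$, because $u$ has at most $P$ hubs and none is big. Levy $P^8R$ on the path $X$ to that port, and connect the two ports in $\mathcal A_r$ with offset $w(X)$.

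2. Use Bellman–Ford to look for a violated cycle inside $N(v)$. If there is one, push it.

3. For each edge $uu'$ with $u\in N(v)$ and $u'\notin N(v)$, let $Q$ be a shortest path from $v$ to $u$ followed by that edge. Let $X$ be the walk $A(v)\,Q\,A(u')^{-1}$, from $c=c(v)$ to $c'=c(u')$. Let $r$ be the scale in $(\tau(Q)/32,\tau(Q)/16]$.
   - If $c=c'$, push $X$ if it is violated.
   - Otherwise, search the current hubs of their proxies in $\mathcal B_r$ for one with links to both $c$ and $c'$. If there is one, close $X$ with these two links, and push the closed walk if it is violated.
   - If there is none, levy $P^2R$ on $X$ and connect an unmatched pair of proxies of $c$ and $c'$. The offset is $w(X)$, computed with the *initial* targets of its two attachments. This counts as one use of each attachment.

In the last case an unmatched pair exists. Indeed, each common hub has fewer than $K/(4P)$ spokes to one of the two sets of proxies. So at most $\frac K{4P}\cdot2KP<K^2$ pairs are matched.

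The walks in step 3 are those of [ASZ20]. Combining them with local cycle tests is due to [KMPS26].

### 5.2 Analysis of correctness

In step 3 we have $\tau(Q)>r(v)/2$ and $r(u')<2(r(v)+\tau(Q))<6\tau(Q)$. Therefore
$$\tau(X)<17\,\tau(Q).\tag{7}$$

**Lemma 5.2.** *If all ports are clean, every $G_i$ is satisfied by some potential.*

*Proof.* We use induction from the last level, which creates no links. Let $\psi$ satisfy $G_{i+1}$. For each port with an anchor, put $\chi(v)=\psi(c(v))+w(A(v))$.

Consider a path $Q$ from step 3. Its closed walk is not violated and has length less than $18\tau(Q)$. Each of its links agrees with $\psi$ up to $\tau(Q)/16$. Hence
$$|w(Q)-(\chi(u')-\chi(v))|\le\big(\tfrac{18}{64}+\tfrac18\big)\tau(Q).$$
Let $Q'$ be any walk from $v$ that stays in $N(v)$ until it leaves by the same edge. Then $\tau(Q')\ge\tau(Q)$, and step 2 gives $|w(Q')-w(Q)|\le2\tau(Q')/64$. So
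$$|w(Q')-(\chi(u')-\chi(v))|\le\tau(Q')/2 .\tag{8}$$

We claim that every cycle $C$ of the port graph has $|w(C)|\le\tau(C)/2$. If $C$ lies in $N(v)$ for some $v$ on it, this follows from step 2. Otherwise, walk around $C$ repeatedly, starting a new segment on leaving the set $N(\cdot)$ of the current segment's first port. Some starting port eventually repeats. Summing (8) between the two occurrences proves the claim for a multiple of $C$, and hence for $C$.

By the negative cycle criterion, some potential satisfies the port graph with half the tolerances. Give each vertex the value of its first port. This differs from its other ports by at most $\tau_{\min}/4$, so $G_i$ is satisfied. ∎

### 5.3 Running time analysis

There are $O(\log S)$ levels. On each, the range of the scales and the magnitude of the offsets grow by a factor $(SP)^{O(1)}$. All numbers are dyadic. So there are at most $\Lambda$ scales, and after a common rescaling all offsets are integers of magnitude at most $2^\Lambda$. We assume from now on that Theorem 4.1 holds for all the hub structures.

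**Lemma 5.3.** *On level $i$, the following bounds hold.*

- *$G_i$ receives at most $S_i$ edges.*
- *The structures $\mathcal A_r$ together have at most $P^2S_i/2$ connections and at most as many spokes. There are at most $n_i$ terminals.*
- *The structures $\mathcal B_r$ together have at most $P^4S_i$ connections and at most as many spokes.*
- *At most $S_i$ attachments and $n_i$ links wear out.*
- *The levies have total weight at most $P^{11}S_iR_i$.*

*Proof.* We use induction on time, for all levels together.

Each $\mathcal A_r$ has at most $4S_i$ resets: $2S_i$ for new ports and $2S_i$ for broken or worn attachments. Theorem 4.1 bounds its connections and spokes. The number of terminals is at most $2/K$ times the number of spokes.

Likewise, each $\mathcal B_r$ has at most $3Kn_i=3P^2S_i$ resets, which gives the third item. So at most $P^4S_i\cdot4P/K\le S_{i+1}$ links are created. Attachments are used at most $2P^4S_i$ times, so at most $S_i$ wear out.

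The levy weight is at most $P^2S_i\cdot P^8R_i+P^4S_i\cdot P^2R_i\le P^{11}S_iR_i$. On level $i+1$ this bound equals $P^{27}n_iR_i$, so at most $n_i$ links wear out. ∎

*Proof of Theorem 5.1(1).* The bounds on pushes and levies follow from the overflow rule and Lemma 5.3. It remains to say when ports become dirty.

A port that becomes clean registers with the links it used, and with all ports in or adjacent to the balls it opened. When a link changes, the ports registered with it become dirty and withdraw their registrations. The same happens to the ports registered at $u$ when an edge or attachment at $u$ changes. So the balls, anchors and tested walks of a clean port are always current.

Call a ball *watched* if a clean port opened it. Among the watched balls of scale $r$ that contain a given port, consider the one opened last. Its search to radius $2r$ found the centers of all the others. So there are at most $KP$ such balls.

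A ball with center $u$ is opened only by $u$ and by ports $v$ for which $u$ is adjacent to $N(v)$. If such a $v$ is clean, then $N(v)$ is watched. Hence each port has $\tilde O(1)$ registrations. So does each link, since its terminal has at most $K$ attachments.

An inspection takes $\tilde O(1)$ time outside the hub structures. It either cleans a port or makes one of $\tilde O(S)$ steps. Each step moves $\tilde O(1)$ targets, and Lemma 5.3 bounds the other internal changes. The time bound follows. ∎

### 5.4 Bounding the gain

*Proof of Theorem 5.1(2).* Extend $\phi$ one level at a time. Ports take the values of their vertices, so chain edges have $z_a=0$. Theorem 4.1(2) gives values to the hubs of each $\mathcal A_r$. Terminals and their proxies inherit these values. Theorem 4.1(2) then gives values to the hubs of each $\mathcal B_r$.

Let $\Gamma_i$ be the gain of the level-$i$ steps on the edges of $G_i$. We show that
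$$\Gamma_i-\Gamma_{i+1}\ge Y\cdot\mathbf 1[\text{level }i\text{ overflowed}]-65Y/P .\tag{9}$$
Summing over the levels proves the theorem.

Let $Z_{\rm att}$ and $Z_{\rm link}$ be the sums of the initial values $|z_a^0|$ over all attachments and all links created on level $i$.

*Pushes.* The differences of $\phi$ cancel around a closed walk. So a level-$i$ push has $\sum_ax_az_a=-w(X)/\bar\tau(X)>1/128$, where the sum includes attachments and links.

Fix an attachment or link. A push lowers its $z$ by $\eta x$. Let $d$ be its total decrease, so that $|d|\le2R$. The usual identity for gradient descent [Zin03] gives
$$\sum xz=\frac{2z^0d-d^2}{2\eta}+\frac\eta2\sum x^2\le\frac{2R}\eta|z^0|-\frac{R^2}{2\eta}\mathbf 1[\text{broken}]+\frac\eta2\sum x^2 ,$$
where the sums run over the pushes of levels $i$ and $i+1$.

The coefficient $R^2/(2\eta)$ is $Y/S_i$ for attachments and $Y/n_i$ for links. So each of the three causes of overflow contributes at least $Y$. The quadratic terms total at most $64Y/P$.

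*Levies on level $i+1$.* A link bears levy weight at most $2P^{27}R$, and has $|z|\le|z^0|+2R$. By Lemma 5.3, these levies gain at most $2P^{27}R\,Z_{\rm link}+2Y/P^2$.

Let $L_1$ and $L_3$ be the gains of the level-$i$ levies in steps 1 and 3. Combining the estimates above,
$$\Gamma_i-\Gamma_{i+1}\ge Y\cdot\mathbf 1[\text{level }i\text{ overflowed}]-\frac{65Y}P+L_1+L_3-4PR\,Z_{\rm att}-5P^{29}R\,Z_{\rm link}.$$
It remains to show that $L_1+L_3$ covers the last two terms.

*Paying for links.* The error of a median is at most twice the mean error, and each spoke contributes to at most one link. By Theorem 4.1(2),
$$Z_{\rm link}\le\frac{8P^2}K\sum\frac{\text{error}}r,$$
summed over the connections in all $\mathcal B_r$.

For such a connection, (7) gives $\bar\tau(X)\le1100r$. Suppose its levy gains $g$ and its attachments are $a,a'$. By the triangle inequality, its error is at most $1100r\,\big(g/(P^2R)+|z_a^0|+|z_{a'}^0|\big)$. Each attachment is used at most $2P^4$ times. Since $P\ge44000$,
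$$5P^{29}R\,Z_{\rm link}\le L_3+2P^6R\,Z_{\rm att}.$$

*Paying for attachments.* A connection in $\mathcal A_r$ whose levy gains $g$ has error at most $2rg/(P^8R)$. So Theorem 4.1(2) gives $Z_{\rm att}\le2L_1/(P^7R)$. Hence $(4PR+2P^6R)Z_{\rm att}\le L_1$, which proves (9). ∎

## 6 An $\tilde O(m\log W/\varepsilon)$ Update Time Algorithm

### 6.1 Detecting distance decreases

Let $1\le\delta\le U$ be powers of two, bounded by a polynomial in $m/\varepsilon$. Consider an incremental graph with integer weights in $[1,U]$, a source $s$, at most $M$ other vertices and at most $4M$ edges. Write $d(v)$ for the current distance from $s$.

Each vertex arrives with an edge from $s$ and a fixed integer *label* $L(v)\in[d(v),U]$. The *drop* of the graph is $\sum_v(L(v)-d(v))$.

**Lemma 6.1.** *There is a detector that permanently flags vertices, with the following guarantee. After each update, either it aborts, or it has flagged at most $M/2$ vertices and every unflagged vertex has $L(v)\le d(v)+\delta$. It takes $\tilde O(M)$ time plus $\tilde O(1)$ per update. With probability at least $1-2^{-\Lambda}$, it aborts only when the drop exceeds $\delta M/1000$.*

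*Proof.* **The detector.** For each vertex $v$, add a *floor* edge $(v,s)$ of weight $\delta-L(v)$. It is removed when $v$ is flagged. Run the solver with $S$ the least power of two above $10^7M\Lambda$. Put
$$\omega=4096\,Y/S,\qquad \theta=\delta/(4U),\qquad q=8Y/(\delta M),$$
and $f_0=\omega/(2U)$. Let $\sigma(f)$ interpolate $\omega/f$ linearly between powers of two. Then $\omega/f\le\sigma(f)\le9\omega/(8f)$ and $|\sigma'(f)|\le2\omega/f^2$.

Each edge $e$, including each floor, has a *flow* $f_e$, initially $f_0$. We represent $e$ by a solver edge with target $w_e-\sigma(f_e)$. Its tolerance $\tau$ is chosen in $(\omega/(4f_e),\omega/(2f_e)]$. When $f_e$ has doubled or halved, we replace the solver edge. So we always have $\omega/(8f_e)<\tau\le\sigma(f_e)<9\tau$.

After each update, call the solver until it rests. A push adds $x_e/\tau$ to $f_e$, and a levy subtracts $y_e/\tau$. A flow that falls below $f_0$ is raised to $f_0$.

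Flag $v$ when the flow on its floor reaches $q$, or when the total levy weight on its floor reaches $\omega/8$. Abort in any of these cases:

- the solver overflows or exceeds the bounds of Theorem 5.1(1);
- more than $M/2$ vertices would be flagged;
- an edge other than a floor reaches flow $Y/\theta$.

Replacing a solver edge requires pushes and levies of total magnitude at least $\omega/8$ on it. So we insert at most $5M+8\cdot129Y/\omega\le S$ edges.

At rest, some $\psi$ has $\psi(v)-\psi(u)\le w_e$ on all edges and remaining floors. Thus $d(v)\ge\psi(v)-\psi(s)\ge L(v)-\delta$ for unflagged $v$.

**Aborts.** Assume that Theorem 5.1 holds and that we abort with drop at most $\delta M/1000$. Take $\phi=(1-\theta)d$, using the distances at that time. For $e=(u,v)$, let $s_e=w_e-\phi(v)+\phi(u)\le2U$. Edges other than floors always had $s_e\ge\theta$. The floor of $v$ has $s_e\ge3\delta/4-(L(v)-d(v))$. Define
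$$\Psi_e=\int_{f_0}^{f_e}\sigma(f)\,df-s_ef_e .$$
Initially $\Psi_e\ge-\omega$, and at the end $\Psi_e\le\omega\Lambda-s_ef_e$. Neither a weight decrease nor raising a flow to $f_0$ lowers $\Psi_e$.

A push or levy with coordinate $\xi$ changes the flow by an amount $\Delta f$ with $|\Delta f|\le8f_e|\xi|/\omega\le f_e/2$. So it increases $\Psi_e$ by at least $(\sigma-s_e)\Delta f-256\xi^2/\omega$.

Since $z_e=(\sigma-s_e)/\tau$, a push gains exactly $(\sigma-s_e)\Delta f$ on $e$. A levy gains
$$|\sigma-s_e|\,y_e/\tau\le(\sigma-s_e)\Delta f+18y_e+2\max(0,-s_e)\,y_e/\tau .$$
The last term is nonzero only on floors. A floor has $f_e\le2q$ and $\sum y_e/\tau\le2q$. Summing over all steps and edges,
$$\Gamma(\phi)\le\frac Y{50}+6q\cdot\text{drop}-\frac{3\delta}4\sum_{\text{floors}}f_e-\theta\sum_{\text{other edges}}f_e .$$
The first two terms total less than $Y/10$. By Theorem 5.1(2), the solver has not overflowed, and the last two sums together subtract less than $Y/5$.

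A flow of $Y/\theta$ would subtract $Y$. So more than $M/2$ vertices met a flagging condition. At most $8Y/(P^2\omega)\le M/4$ of them did so through levies. The others subtract at least $\frac{3\delta}4\cdot q\cdot\frac M4>Y$, a contradiction. ∎

*Proof of Theorem 1.2.* Run the same procedure without floors, with all weights $-1$, with $\theta=1$, and with $M$ and $U$ equal to a power of two in $[2m,4m)$.

While the graph is acyclic, take $\phi$ to be $-2$ times the rank in a topological order of the non-isolated vertices. Then $1\le s_e\le2U$, so the calculation above excludes an abort. Once there is a cycle, no potential is feasible. The solver then cannot rest, and the procedure aborts. ∎

### 6.2 Maintaining distances with additive error

Let $H$ have a source $s$ and $N$ other vertices, where $N$ is a power of two. Initially it has only an edge of weight $U$ from $s$ to each vertex. Apart from that edge, each vertex has in-degree and out-degree at most 3. Weights are integers in $[1,U]$.

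**Lemma 6.2.** *We can assign labels so that, after each update, every vertex $v$ has received a label of at most $d_H(s,v)+\delta\log_2N$, and no label is below its distance. With high probability, the time is $\tilde O(NU/\delta)$ plus $\tilde O(1)$ per update.*

*Proof.* **The data structure.** We use the recursion of [Liu25], halving the size at each step. Tier $j$ handles a graph $H_j$ with at most $2^j$ vertices besides $s$. The top tier handles $H$. Tier 0 keeps the label of its single vertex exact.

Every other tier works in *phases*. A phase starts by setting all labels $L_j$ to exact distances with Dijkstra's algorithm. It then starts a detector with $M=2^j$ and an empty instance of tier $j-1$. A vertex that arrives later is labeled with the weight of its source edge. An abort starts a new phase.

Whenever the detector finishes an update, we bring $H_{j-1}$ up to date. It consists of the flagged vertices and the edges between them. A flagged vertex $v$ arrives with a source edge of weight $L_j(v)$. For each edge $(u,v)$ with $u$ unflagged, this weight is lowered to $L_j(u)+w(u,v)$ if that is smaller. Here $s$ counts as unflagged, with label 0.

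**Correctness.** For flagged $v$,
$$d_{H_j}(s,v)\le d_{H_{j-1}}(s,v)\le d_{H_j}(s,v)+\delta .$$
The lower bound holds because labels are upper bounds. For the upper bound, consider the last unflagged vertex on a shortest path. Induction over the tiers gives the claimed accuracy.

**Running time.** Fix a phase of tier $j$. The final drops of the phases of tier $j-1$ inside it telescope. Their sum is at most the final drop of the enclosing phase. So on every tier, the final drops of all phases total at most $NU$.

Let $p_j$ be the number of phases on tier $j$. Lemma 6.1 gives $p_j\le p_{j+1}+1000NU/(2^j\delta)$, with $p_{j+1}$ replaced by 1 on the top tier. Hence $2^jp_j=O(NU/\delta)$.

A phase costs $\tilde O(2^j)$, and its flags create $O(2^j)$ updates for the next tier. Every other update is forwarded at most once per tier. ∎

### 6.3 Weighted graphs

*Proof of Theorem 1.1.* We use standard rounding. Discard self-loops and round all weights up to powers of $1+\varepsilon$. An update that leaves the rounded weight unchanged takes constant time.

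Let $N$ be the least power of two above $2m$. For each power of two $B\in[1,2mW]$, build a graph $H^B$ as follows. Its $N$ vertices are assigned as needed: one is a copy of $s$, and each end of an edge of $G$ gets its own copy of its vertex. Join consecutive copies of a vertex in both directions by edges of weight 1. A new source has an edge of weight $U=8N/\varepsilon$ to every vertex. We lower its edge to the first copy of $s$ to weight 1.

Measure the weights of $G$ in units of $\varepsilon B/N$, rounding up, and omit edges heavier than $U$. Apply Lemma 6.2, with $\delta$ the largest power of two that is at most $N/\log_2N$.

A weight decrease matters to $H^B$ only if the old weight exceeds one unit and the new weight is at most $U$ units. This happens $\tilde O(1/\varepsilon)$ times per edge. So each of the $O(\log(mW))$ graphs costs $\tilde O(m/\varepsilon)$.

Set $\hat d(s)=0$. For $v\ne s$, consider all labels below $U$ ever given to a copy of $v$ in any $H^B$. Let $\hat d(v)$ be the least of them after conversion to the original units, or $\infty$ if there is none.

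Suppose $d(s,v)\in(B/2,B]$. A shortest path corresponds to a path with at most $N$ edges in $H^B$, each of which adds at most one unit. Lemma 6.2 adds at most $N$ more units. The resulting label is below $U$, and
$$\hat d(v)\le(1+\varepsilon)d(s,v)+2\varepsilon B\le(1+5\varepsilon)d(s,v).$$

Every label below $U$ either repeats an earlier label of the same copy, or equals an earlier label of an in-neighbor plus an edge weight. So we can store with each label and source edge the last edge of $G$ used to derive it. When $\hat d(v)$ decreases, that edge $(u,v)$ becomes the parent edge of $v$.

At that time $\hat d(u)+w(u,v)\le\hat d(v)$, and later decreases of $\hat d(u)$ or $w(u,v)$ preserve this. Since weights are positive, the parent edges form a tree rooted at $s$. Its path to $v$ has weight at most $\hat d(v)$. This proves $\hat d(v)\ge d(s,v)$ and answers path queries. Rescaling $\varepsilon$ completes the proof. ∎
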